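\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Pone}{{\mathbb P}^1}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Mel}{\mathrm{Mel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ba}{\mathbf a}

\title{On the structure of perverse sheaves on higher dimensional tori}
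\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Gabber--Loeser classification of perverse sheaves of Euler characteristic one to arbitrary Euler characteristic. A pure irreducible perverse sheaf of Euler characteristic $N$ on a torus over a finite field, not invariant under a translation, is the convolution of a hypergeometric sheaf with a sheaf that lives on a subtorus of dimension at most $9(N-1)$. This holds in every characteristic and for arbitrary ramification. The corresponding character sums therefore depend, up to Gauss sums, on a bounded number of characters.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of the finite field $\Fq$, and $T=\Gm^r$ a split torus. Fix a prime $\ell$ different from the characteristic $p$ and a non-trivial additive character $\psi$. An $\ell$-adic perverse sheaf $M$ on $T$, defined over $\Fq$ and with trace function $t_M$, gives a family of sums
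$$
\widehat M(\chi)=\sum_{x\in T(\mathbb F_{q^m})}t_M(x)\chi(x)
$$
indexed by $r$-tuples of multiplicative characters. The Euler characteristic $e(M)$ is non-negative, and for most $\chi$ the sum is the trace of Frobenius on a space of dimension $e(M)$.

Gabber and Loeser \cite{GL} showed that perverse sheaves on $T_k$, modulo the \emph{negligible} ones (those with $e(M)=0$), form a Tannakian category $\PP(T)$ under convolution, in which $M$ has dimension $e(M)$. Its Tannakian groups govern the distribution of the sums $\widehat M(\chi)$, by work of Katz \cite{K12} for $r=1$ and of Forey, Fres\'an and Kowalski \cite{FFK} in general. Gabber and Loeser also determined the objects of dimension one. They are the translates of the hypergeometric sheaves
$$
\HH_{A,\rho}=\iota_{1!}(\LL_\psi\otimes\LL_{\rho_1})[1]\ast\cdots\ast\iota_{n!}(\LL_\psi\otimes\LL_{\rho_n})[1],
$$
where $n\geq 0$, the $\rho_i$ are multiplicative characters and the $\iota_i:\Gm\to T$ are given by the columns of an integer matrix $A$. The sums $\widehat\HH_{A,\rho}(\chi)$ are products of Gauss sums. This result extends the one-dimensional theory of \cite{K90}, and is the $\ell$-adic counterpart of the theorems of Ore--Sato and Loeser--Sabbah \cite{LS}. Rojas-Le\'on used it to determine the relations among Gauss sums \cite{RL22}, and has recently computed the generic rank of $\HH_{A,\rho}$ in almost all characteristics \cite{RL26}.

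We know of no structure theorem for these $\ell$-adic sheaves in Euler characteristic $N\geq 2$. There are two obvious ways to build such sheaves on a torus of large dimension without increasing $N$: extend by zero from a subtorus, and convolve with a hypergeometric sheaf. Our main result says that everything arises in this way from a torus whose dimension is at most linear in $N$.

\begin{theorem}\label{main}
Let $M$ be a pure, geometrically irreducible perverse sheaf on $T$ with $e(M)=N\geq 2$, not geometrically isomorphic to any of its non-trivial translates. After a finite extension of $\Fq$, there exist a hypergeometric sheaf $\HH_{A,\rho}$, a subtorus $S\subseteq T$ with
$$
\dim S\leq 6N-5+2\lfloor\log_2N\rfloor\leq 9(N-1),
$$
and a pure perverse sheaf $M_0$ supported on a translate of $S$, such that $M\cong\HH_{A,\rho}\ast M_0$ in $\PP(T)$.
\end{theorem}

The bound does not depend on $r$, on $p$, or on the rank and ramification of $M$. If $M_0$ is supported on $tS$, then $\widehat M_0(\chi)$ is $\chi(t)$ times a function of $\chi|_S$. For arbitrary sheaves we get:

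\begin{corollary}\label{sums}
Let $M$ be a mixed perverse sheaf on $T$. After a finite extension of $\Fq$, there exist $n\geq1$, hypergeometric sheaves $\HH_j$, and pure perverse sheaves $M_j$ supported on translates of subtori of dimension at most $9(e(M_j)-1)$, with $\sum_je(M_j)=e(M)$, such that
$$
\widehat M(\chi^n)=\sum_j\widehat\HH_j(\chi)\,\widehat M_j(\chi)
$$
over every finite extension and for every $\chi$ outside a fixed finite union of translates of proper cotori. Under the hypotheses of Theorem \ref{main} one can take $n=1$, and there is a single term.
\end{corollary}

The dimension can also be bounded in terms of the Tannakian group alone.

\begin{corollary}\label{group}
Let $M$ be pure, geometrically irreducible and not negligible, with connected geometric Tannakian group $G$. Then $M\cong\HH_{A,\rho}\ast M_0$ as above, with $\dim S\leq 9\dim[G,G]$.
\end{corollary}

\begin{remark}
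Linear growth in $N$ is the best possible: there are examples that require $\dim S=N+1$. We make no such claim about the constant. The hypothesis on translates cannot be dropped (see section \ref{examples} for both facts), but it always holds for the constituents of the direct image by a suitable isogeny.
\end{remark}

The proof takes place on the space of characters. There the $\ell$-adic Mellin transform satisfies no difference equation. As a substitute we use Frobenius weights, together with an action of the Tannakian group of a quotient torus on the completion of the Mellin transform along a translated cotorus. Three ideas are borrowed. The functors that produce this action are relative versions of Deligne's fibre functor \cite[Appendix]{K12}. We extract extensions from a reducible specialization as in Ribet's lemma \cite{Rib}. The final count is a Sylvester--Gallai argument in the style of Edelstein and Kelly \cite{EK}; a related boundedness phenomenon for hyperplane arrangements appears in \cite{PY}.

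Sections \ref{general} and \ref{restriction} set up these tools. In section \ref{degeneration} we show that, after a hypergeometric twist, $M$ becomes unipotent once at most $4(N-1)$ conditions are imposed on the characters. In section \ref{crossing} we attach to unipotent objects a system of matrices that satisfy a Yang--Baxter equation, and bound the dimension spanned by an irreducible system. The results above are proved in section \ref{proof}, and section \ref{examples} contains the examples.

\section{Generalities on the Mellin transform}\label{general}

Sheaves and morphisms are taken over $k$, and all direct images are derived. A \emph{mixed} or \emph{pure} sheaf comes with a model over a finite field, which we enlarge whenever convenient. We use freely the results of \cite[\S5]{BBD}. In particular, Frobenius stable subquotients of a mixed perverse sheaf are mixed, its simple constituents are pure, and pure perverse sheaves are semisimple over $k$.

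Every object of $\PP(T)$ has a unique \emph{minimal} representative, with no negligible subobject or quotient, and its support is by definition that of this representative. We write $\delta_t$ for the punctual sheaf at $t$, $\delta=\delta_1$ for the unit object, $\End\,M=M\ast M^\vee$, and $\Pi(T)$ for the Tannakian group of $\PP(T)$. For a subtorus $S$, let $\Pi_S$ be the kernel of the surjection $\Pi(T)\to\Pi(S)$. Let $e_S(M)$ be the Euler characteristic of the largest quotient of $M$ in $\PP(T)$ supported on $S$, that is, the dimension of the space of $\Pi_S$-invariant linear forms on $M$. If $M$ has no negligible quotient, then $e_S(M)=e(\pH^0(M|_S))$.

Let $\CC(T)$ be the scheme of characters of the tame fundamental group of $T$, and $\LL_T$ the universal Kummer sheaf. The scheme $\CC(T)$ is regular, and torsion points are dense in each of its connected components. The Mellin transforms $\Mel_!(M)=\mathrm R\Gamma_c(T,M\otimes\LL_T)$ and $\Mel_*(M)=\mathrm R\Gamma(T,M\otimes\LL_T)$ are perfect complexes on $\CC(T)$, compatible with base change \cite[\S3 and Appendix A]{GL}. If $M$ is perverse, $\Mel_!(M)$ is locally a complex of free modules in degrees $\geq0$.

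A \emph{flat} of codimension $d$ is a fibre of the restriction map $\CC(T)\to\CC(S)$ for a $d$-dimensional subtorus $S$. It is a \emph{torsion} flat if it lies over a torsion point. A \emph{wall} is a flat of codimension one, so it has the form $F=\{\chi:c^*\chi=\alpha\}$ for a primitive cocharacter $c\in X_*(T)$. We call $c$ the \emph{direction} of $F$, and a choice between $c$ and $-c$ an \emph{orientation}. The word \emph{general} means ``outside a finite union of proper flats''. To an oriented wall we attach the sheaf $\mathcal K_F=c_*(\LL_\psi\otimes\LL_{\alpha^{-1}})[1]$.

Given a quotient $f:T\to T/S$ and $\chi\in\CC(T)$, put $Q_\chi M=f_!(M\otimes\LL_\chi)$. We will use the following known results.
\begin{enumerate}
\item[(F1)] If $\chi|_S$ is general, then $Q_\chi M\to f_*(M\otimes\LL_\chi)$ is an isomorphism. So $Q_\chi M$ is perverse if $M$ is, and it is pure if moreover $M$ is pure and $\chi$ is torsion (\cite[4.1.1$'$]{GL}, \cite[Theorems 2.9 and 2.11]{FFK}).
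\item[(F2)] A simple negligible sheaf has the form $\LL_\chi\otimes\pi^*B[1]$, where $\pi$ is the quotient by a one-dimensional subtorus and $B$ is simple \cite[5.1.1]{GL}.
\item[(F3)] Fix an orientation of every wall. Each $H\in\PP(T)$ with $e(H)=1$ is, in a unique way, the convolution of a $\delta_t$ and finitely many powers $\mathcal K_F^{m_F}$ with $m_F\in\ZZ$ \cite[8.6.1]{GL}.
\item[(F4)] A pure object of $\PP(\Gm)$ with finite Tannakian group is punctual \cite[Theorem 6.4]{K12}.
\end{enumerate}
If $M$ is mixed, the locus where $\Mel_!(M)\to\Mel_*(M)$ is not an isomorphism is stable under $\chi\mapsto\chi^q$. So is the smallest finite union of flats containing it, and therefore this locus lies in finitely many \emph{torsion} walls.

\begin{lemma}\label{codim}
Let $M$ be perverse. Then $H^i\Mel_!(M)$ is supported on finitely many flats of codimension two for $i\geq2$, and also for $i=1$ if $M$ has no negligible quotient.
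\end{lemma}

\begin{proof}
By (F1), for $i\geq 1$ the support lies in finitely many walls. The restriction of $\Mel_!(M)$ to a wall through $\chi$ is the Mellin transform of $\pi_!(M\otimes\LL_\chi)$, where $\pi$ is the quotient by the direction of the wall. This complex lies in perverse degrees $0$ and $1$. If its $\pH^1$ is $B\neq0$, adjunction gives a non-zero map $M\otimes\LL_\chi\to\pi^*B[1]$, so $M$ has a negligible quotient. Now apply (F1) to the perverse cohomology sheaves.
\end{proof}

\begin{lemma}\label{hom}
Choose a generic point $\eta_F$ of every wall $F$. For a perverse sheaf $M$,
$$
0\leq\dim\Hom_{\PP}(M,\delta)-\dim\Hom(M,\delta)\leq\sum_F\mathrm{length}_{\eta_F}H^1\Mel_!(M).
$$
\end{lemma}

\begin{proof}
Let $M'\subseteq M$ be the smallest subobject with negligible quotient $B$. Then $\Hom_\PP(M,\delta)=\Hom(M',\delta)$, so the difference lies between $0$ and $\dim\Ext^1(B,\delta)$. For a simple negligible $B_0$, the space $\Ext^1(B_0,\delta)$ is dual to the stalk $\HH^{-1}(B_0)_1$. By (F2) it vanishes unless $B_0=c_*\LL_{\alpha^{-1}}[1]$ for some wall $F=(c,\alpha)$. In that case it has dimension one, and $H^1\Mel_!(B_0)$ has length one at $\eta_F$.

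At $\eta_F$ the Mellin transform of a negligible sheaf is concentrated in degree one, since its $H^0$ is both torsion and torsion free, and the higher groups vanish by Lemma \ref{codim}. So the length of $H^1$ is additive on negligible sheaves. Finally, $H^1\Mel_!(M)\to H^1\Mel_!(B)$ is onto at $\eta_F$, again by Lemma \ref{codim}.
\end{proof}

\begin{proposition}\label{generic}
Let $M$ be perverse and $S\subseteq T$ a subtorus.
\begin{enumerate}
\item If $\chi|_S$ is general, then $\dim\Hom_\PP(Q_\chi M,\delta)=e_S(M)$.
\item Suppose that $T/S=\Gm$ and that $M$ is simple and not negligible. For general $\chi$, $Q_\chi M$ has no negligible quotient. If $M$ is not supported on a translate of $S$, then for general $\chi$ in any given component of $\CC(T)$ it has no punctual quotient in $\PP(\Gm)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $M$ has no negligible quotient. A flat of codimension two meets a general fibre of $\CC(T)\to\CC(S)$ in codimension two, or not at all. So the support of $H^1\Mel_!(Q_\chi M)$ has codimension at least two, which gives the first claim in (2). By Lemma \ref{hom}, it also gives
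$$
\Hom_\PP(Q_\chi M,\delta)=\Hom(Q_\chi M,\delta)=H^0_c(S,M\otimes\LL_\chi)^\vee.
$$
By (F1) this has dimension $e(\pH^0(M|_S))$, which proves (1).

As $\chi$ varies in a component of $\CC(T)$, the $Q_\chi M$ are specializations of one constructible complex. They are therefore lisse outside a fixed finite set, which contains the support of any punctual constituent. Applying (1) to finitely many translates of $M$ finishes the proof.
\end{proof}

\section{Restriction to flats}\label{restriction}

\subsection{The restriction functors}
Let $F=(c,\alpha)$ be an oriented wall. Write $T=\Gm\times T'$, with $c$ the inclusion of the first factor and $\pi:T\to T'$ the projection. For a complex $K$ on $T$, let $JK$ be its extension to $\Pone\times T'$ by $j_!$ along $0\times T'$ and by $j_*$ along $\infty\times T'$. Let $\pi_+K$ be the direct image of $JK$ on $T'$, and define $\pi_-$ by exchanging $0$ and $\infty$. There are natural maps $\pi_!\to\pi_\pm\to\pi_*$. The functor $\pi_+$ is a $*$-direct image from $\mathbb A^1\times T'$ and also a $!$-direct image from $(\Pone\setminus0)\times T'$. By Artin's theorem it is $t$-exact.

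Let $O=\Ql[[y]]$ be the completed local ring of $\CC(\Gm)$ at $\alpha$, with $y$ the logarithmic coordinate, and let $\LL_n$ be the universal Kummer sheaf over $O/y^n$. If $\alpha$ is torsion then $\LL_n$ is mixed, and $y$ has weight $-2$. For $M$ perverse and $?\in\{!,+,-,*\}$, put
$$
M^?_n=\pi_?(M\otimes\LL_n),\qquad M|_F=M_1^+.
$$
The cones of the maps between the $M_n^?$ are boundary terms at $0$ and $\infty$. Each of these is, up to a shift, the cone of $\nu\pm y$ on $\Psi\otimes O/y^n$, where $\Psi$ is the perverse sheaf of unipotent nearby cycles of $M\otimes\LL_\alpha$ and $\nu$ is the logarithm of monodromy \cite{Bei}. So the four complexes $M_n^?$ have the same class in the Grothendieck group. Moreover, the perverse cohomology of the cones has length bounded independently of $n$, and is killed by a fixed power of $y$.

In particular $e(M|_F)=e(M)$, and $M\mapsto M_n^\pm$ is an exact functor $\PP(T)\to\PP(T')$. Given a fibre functor $\omega$ on $\PP(T')$, put $V^\pm(M)=\varprojlim\omega(M_n^\pm)$. These are free $O$-modules of rank $e(M)$ with an action of $\Pi(T')$, and $V^+[1/y]=V^-[1/y]$.

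\begin{lemma}\label{tensor}
$V^+$ and $V^-$ are tensor functors.
\end{lemma}

\begin{proof}
Let $K=M\otimes\LL_n$ and $K'=M'\otimes\LL_n$, and take convolutions over $O/y^n$, so that $K\ast K'=(M\ast M')\otimes\LL_n$. The multiplication of $T$ extends to $\mathbb A^1\times T'$ and to $(\Pone\setminus0)\times T'$, and in both cases the preimage of $T$ is $T\times T$. The two descriptions of $\pi_+$ and the K\"unneth formula then give maps
$$
\pi_+K\ast_!\pi_+K'\to\pi_+(K\ast_!K')\to\pi_+(K\ast_*K')\to\pi_+K\ast_*\pi_+K'.
$$
In the limit we get $V^+(M)\otimes V^+(M')\to V^+(M\ast M')\to V^+(M)\otimes V^+(M')$. After inverting $y$ we can replace $\pi_+$ by $\pi_!$ or $\pi_*$, and the two maps become the K\"unneth isomorphism and its inverse. So their composite is the identity, and both are isomorphisms since the ranks agree. The associativity and commutativity constraints can also be checked after inverting $y$.
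\end{proof}

We can iterate the construction. A basis $\ba=(a_1,\ldots,a_r)$ of $X_*(T)$ identifies $T$ with $\Gm^r$. Write $T=S\times T'$, where $S$ is the product of the first $d$ factors, and let $X$ be the flat over $\alpha\in\CC(S)$. Let $R=\Ql[[y_1,\ldots,y_d]]$ be the completed local ring at $\alpha$. For $I=(y_1^{n_1},\ldots,y_d^{n_d})$ put
$$
M_I=(\cdots(M^+_{n_1})\cdots)^+_{n_d},\qquad M|_X=M_{(y_1,\ldots,y_d)},\qquad V(M)=\varprojlim\omega(M_I).
$$
Then $V$ is an exact tensor functor from $\PP(T)$ to free $R$-modules with an action of $\Pi(T')$. This action is trivial on objects supported on $S$, so it is given by elements of $\Pi_S$. For $d=r$, the functor $M\mapsto M|_X$ is a fibre functor.

If $\alpha$ is general, the boundary terms vanish at every step by (F1), and $M|_X=Q_\alpha M$. So Proposition \ref{generic}(1) says that, for a given $M$ and general $\alpha$, the groups $\Pi(T')$ and $\Pi_S$ have the same invariant forms on $M|_X$.

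We will use twice the following observation. Let $f:\Pone\times T'\to\Pone\times T''$ be a morphism such that the preimages of $0\times T''$ and $\infty\times T''$ are $0\times T'$ and $\infty\times T'$. Then the ``forget supports'' map factors as
\begin{equation}\label{factor}
f_!JK\to Jf_!K\to Jf_*K\to f_*JK.
\end{equation}

The next result is the analogue of Proposition \ref{generic} for special flats.

\begin{proposition}\label{formal}
Let $\KK$ be the fraction field of $R$. For every $\alpha$ and every $M\in\PP(T)$, the groups $\Pi(T')$ and $\Pi_S$ have the same invariants in $V(M)\otimes\KK$.
\end{proposition}

\begin{proof}
We first show that, for $d=1$ and any subtorus $S'\subseteq T'$,
\begin{equation}\label{growth}
e_{S'}(M_n^+)\leq n\,e_{\Gm\times S'}(M)+C
\end{equation}
with $C$ independent of $n$. We may assume that $M$ has no negligible quotient, so that $M_n^!$ is perverse.

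Suppose that $S'$ is trivial. Replacing $M_n^+$ by $M_n^!$ changes the left hand side by a bounded amount. The Mellin transform of $M_n^!$ is $\Mel_!(M)\otimes^{L}O/y^n$. At a generic point of a wall of $\CC(T')$, the length of its $H^1$ is at most the sum of the lengths of $H^1\Mel_!(M)$ and $H^2\Mel_!(M)$ at the corresponding point of codimension two of $\CC(T)$. By Lemma \ref{codim} these lengths are finite, and zero for all but finitely many walls. By Lemma \ref{hom} it is then enough to bound the dimension of $\Hom(M_n^!,\delta)=H^0_c(S,M\otimes\LL_n)^\vee$. This dimension is $n\,e_S(M)$ up to a bounded error, because $\Mel_!(M|_S)$ is a perfect complex whose $H^0$ has generic rank $e_S(M)$.

For arbitrary $S'$, take a general character $\chi$ of $S'$ and apply (\ref{factor}) to the quotient by $S'$. It shows that $Q_\chi(M_n^+)$ is a direct summand of $(Q_\chi M)_n^+$ for all $n$. They have the same Euler characteristic, so they are isomorphic modulo negligible sheaves. Hence
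$$
e_{S'}(M_n^+)\leq\dim\Hom_\PP((Q_\chi M)_n^+,\delta)\leq n\,e_{\Gm}(Q_\chi M)+C.
$$
By Proposition \ref{generic}, applied to $\Gm$ and to $\Gm\times S'$, we have $e_{\Gm}(Q_\chi M)=e_{\Gm\times S'}(M)$. This proves (\ref{growth}).

Let now $d$ be arbitrary and $\varepsilon>0$. Applying (\ref{growth}) $d$ times gives
$$
\dim\Hom_\PP(M_I,\delta)\leq(e_S(M)+\varepsilon)\,n_1\cdots n_d\qquad\text{for }1\ll n_1\ll\cdots\ll n_d.
$$
Since $R/I$ is self-dual, the left hand side is the dimension of the space of invariant $R$-linear maps $V(M)\to R/I$. Suppose that $V(M)$ has $m$ independent invariant $R$-linear forms, and let $h\neq0$ be an $m\times m$ minor of their matrix. Their reductions generate a space of dimension at least $m\dim h(R/I)\geq m\prod(n_i-C')$, where $C'$ is the order of $h$. So $m\leq e_S(M)$. Thus every $\Pi(T')$-invariant form is $\Pi_S$-invariant, and we conclude by applying this to $M^\vee$.
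\end{proof}

\subsection{Lattices}
For a basis $\ba$, let $\EE_\ba(M)$ be the result of applying $\pi_+$ to $M\otimes\LL_T$ in the directions $a_1,\ldots,a_r$ successively. It is a perfect complex on $\CC(T)$ whose fibres lie in degree zero, hence a vector bundle of rank $e(M)$. Its completions are the modules $V(M)$ for $d=r$. The maps $\Mel_!(M)\to\EE_\ba(M)\to\Mel_*(M)$ are isomorphisms wherever their composite is. So the $\EE_\ba(M)$ are lattices in the generic Mellin transform, which agree outside finitely many walls. We call a cocharacter \emph{$\ba$-positive} if its last non-zero coordinate is positive.

\begin{lemma}\label{sign}
At the generic points of a wall $F$, the lattice $\EE_\ba(M)$ depends only on which of the two orientations of $F$ is $\ba$-positive.
\end{lemma}

\begin{proof}
Let $c$ be the $\ba$-positive direction of $F$, let $i$ be the index of its last non-zero coordinate, and let $v:T\to\Gm$ be the $i$-th coordinate. We compare $\ba$ with a basis $\mathbf c$ that begins with $c$. For $\chi\in F$, consider the formal arc through $\chi$ in $\chi\cdot v^*\CC(\Gm)$, which is transversal to $F$. It suffices to show that, for a Zariski dense set of $\chi\in F$, both $\EE_{\mathbf c}$ and $\EE_\ba$ restrict on this arc to the lattice $V^+$ of $v_!(M\otimes\LL_\chi)$ at the trivial character.

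Write $T=\Gm\times T'$ using $\mathbf c$. Since $v(c)>0$, the map $v$ extends to a map $\Pone\times T'\to\Pone$ to which (\ref{factor}) applies. Let $K$ be the twist of $M$ by the Kummer sheaf over a finite order part of the arc. Taking cohomology on $\Pone$ we get
$$
\mathrm R\Gamma_c(T',\pi_+K)\to\mathrm R\Gamma(\Pone,Jv_!K)\to\mathrm R\Gamma(T',\pi_+K).
$$
For general $\chi\in F$ the composite is an isomorphism, both ends compute $\EE_{\mathbf c}$, and $v_!K$ is perverse. The three terms lie in degree zero and have the same dimension, so both maps are isomorphisms.

For $\ba$, the first $i-1$ steps are given by $Q_\chi$ if $\chi\in F$ is general. We are then in the previous situation on a quotient torus, provided that the last $r-i$ coordinates of $\chi$ are general with respect to the first $i$. These coordinates do not appear in the equation of $F$, so such $\chi$ are dense in $F$.
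\end{proof}

For an oriented wall $F$ with local equation $y$, we thus have two lattices $\EE^+_F(M)$ and $\EE_F^-(M)$, compatible with tensor products. They restrict to $V^+$ and $V^-$ on general arcs in the direction of the first factor of $\CC(\Gm\times T')$. We say that $M$ is \emph{regular along $F$} if they agree. The sheaf $\mathcal K_F$ is regular along every other wall, and $\EE_F^+(\mathcal K_F)=y\,\EE_F^-(\mathcal K_F)$, because $\LL_\psi$ is unramified of rank one at $0$ and totally wild at $\infty$. So $\EE_F^+(H)=y^{m_F}\EE^-_F(H)$ in the notation of (F3).

\begin{lemma}\label{regular}
Let $M\in\PP(T)$ be non-zero.
\begin{enumerate}
\item If $M|_F$ is simple, or if $\End\,M$ is regular along $F$, then $M\ast\mathcal K_F^m$ is regular along $F$ for some $m\in\ZZ$.
\item Let $v:T\to\Gm$ be a primitive character. Suppose that $M$ is regular along every wall whose direction is not in $\ker v$. Then for general $\chi$ the minimal representative of $v_!(M\otimes\LL_\chi)$ is totally wild at $0$ and $\infty$.
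\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two lattices are proportional. In the first case, $V^+$ and $V^-$ are $\Pi(T')$-stable and $V^+/y$ is irreducible. In the second, the lattices have the same ring of endomorphisms. The ratio is the same on all components of $F$, by (F3) for $\det M$.

(2) Let $a_1,\ldots,a_{r-1}$ be a basis for $\ker v$. By Lemma \ref{sign}, the bundles attached to the bases $(a_1,\ldots,a_{r-1},\pm a_r)$ agree in codimension one, so they are equal. Hence the minimal representative $K$ of $v_!(M\otimes\LL_\chi)$ is regular at every point of $\CC(\Gm)$. Since $K$ has no Kummer subobject or quotient, there is an exact sequence of vector bundles
$$
0\to\Mel_!(K)\to\EE_{(1)}(K)\oplus\EE_{(-1)}(K)\to\Mel_*(K)\to0.
$$
The two middle lattices are equal, so $\Mel_!(K)=\Mel_*(K)$. This means that no tame character occurs in $K$ at $0$ or $\infty$.
\end{proof}

Direct image by an isogeny is an exact tensor functor, and we will use it to make Tannakian groups connected. For the next lemma compare \cite[Chapters 6 and 8]{K12} when $r=1$, and \cite{Pod} in characteristic zero. We write $[n]$ for the $n$-th power map of $T$.

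\begin{lemma}\label{connected}
Let $M$ be pure. There is a finite subgroup $\Gamma\subset T(k)$ such that $\varphi_*M$ has connected Tannakian group for every isogeny $\varphi$ that kills $\Gamma$. If the group of $M$ is connected, one can take $\Gamma$ trivial.
\end{lemma}

\begin{proof}
Let $P$ be simple and pure, with finite Tannakian group. For each coordinate $v$ and general torsion $\chi$, the object $v_!(P\otimes\LL_\chi)$ is the image of $P$ under a tensor functor, so it is punctual by (F4). By Proposition \ref{generic}(2), $P=\delta_t$ for some $t$.

The $\delta_t$ in the category generated by $M$ form a finitely generated torsion group $\Gamma$. A simple object of the category generated by $\varphi_*M$ is a constituent of $\varphi_*P$, for some simple $P$ in the category generated by $M$. If it has finite Tannakian group it is punctual. Then so is $P$, and $\varphi_*P=\delta$.
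\end{proof}

\section{Degeneration to a unipotent object}\label{degeneration}

In this section we restrict $M$ to successive walls until all its constituents coincide. We need three results. The first one deals with sheaves that no single wall can break.

\begin{proposition}\label{clean}
Let $M$ be simple, pure and regular along every wall, with $e(M)=N\geq2$. Suppose that $\delta$ is the only punctual constituent of $\End\,M$. Then $M$ is supported on a translate of a subtorus of dimension at most $N-1$.
\end{proposition}

\begin{proof}
Translating $M$ and shrinking $T$, we may assume that the support of $M$ contains $1$ and generates $T$. We must show that $r\leq N-1$. Write $\End\,M=\delta\oplus\End^0M$. Choose a primitive character $v$, with kernel $S$, such that no constituent of $\End^0M$ is supported on $S$. Let $\chi$ be a torsion character in a small enough non-empty open subset of a component of $\CC(T)$. By Proposition \ref{generic} and Lemma \ref{regular}, $Q_\chi M=\FF[1]$ for a pure irreducible middle extension $\FF$ on $\Gm$, totally wild at $0$ and $\infty$.

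Every $u\in H^1(T,\Ql)$ defines an extension of the constant sheaf by itself, and by tensor product an extension $M_u$ of $M$ by $M$. If we view $u$ as a tangent vector to $\CC(T)$, then $Q_\chi M_u$ is the first order deformation of $Q_\chi M$ in the direction $u$.

We claim that $Q_\chi M_u$ splits only if $u=0$. Suppose that it splits. All the $M_u$ are quotients of one universal extension $\tilde M$, so Proposition \ref{generic} for $\tilde M\ast M^\vee$ shows that $M_u$ splits as a representation of $\Pi_S$. The trace of its class in $H^1(\Pi(T),\End\,M)$ is the class of $(\det M)_u$. This is zero, since $\det M$ is everywhere regular, and so punctual by (F3). As $\End^0M$ has no $\Pi_S$-invariants, the inflation-restriction sequence shows that $M_u$ splits in $\PP(T)$. Being minimal, it splits as a perverse sheaf. Taking traces on a smooth dense open subset $Y$ of the support where $M$ is lisse, we get $u|_Y=0$. The characters of $T$ inject into the lattice $\mathcal O(Y)^\times/k^\times$, so $u=0$ by Kummer theory.

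For a small enough open set $U\subseteq\Gm$ we thus have an injective, Frobenius equivariant map
$$
H^1(T,\Ql)\to H^1(U,\End\,\FF),\qquad u\mapsto\theta_u.
$$
Its source is pure of weight two, while $H^1_c(U,\End\,\FF)$ has weights $\leq1$ \cite[3.3.1]{Del}. So $u$ is determined by the restrictions $\theta_{u,t}$ of $\theta_u$ to the inertia groups $I_t$, for $t\in\Pone\setminus U$. By local duality we view $\theta_{u,t}$ as the linear form $\phi\mapsto\mathrm{tr}(\phi\,\theta_{u,t})$ on the algebra $A_t=\End_{I_t}(\FF)$, with values in $H^1(I_t,\Ql)=\Ql(-1)$. These forms satisfy four conditions.

(i) By Frobenius equivariance, $\theta_{u,t}$ factors through the weight zero quotient of $A_t$. By \cite[1.8.4]{Del}, this is a product of matrix algebras, one for each isomorphism class of indecomposable summands of $\FF|_{I_t}$.

(ii) It vanishes on commutators. Indeed, over a dense open subset of our component of $\CC(T)$, the generic stalks of the $Q_\chi M$ form a vector bundle with an action of $I_t$. The kernel of $I_t\to\ZZ_\ell(1)$ acts through a finite quotient. By generic flatness, after shrinking the open subset the formation of $I_t$-endomorphisms commutes with base change. So every $\phi\in A_t$ lifts to the deformation, that is, $\phi\,\theta_{u,t}=\theta_{u,t}\,\phi$.

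(iii) For $t\in\Gm$ it vanishes on the factor attached to the trivial representation. Indeed, $Q_\chi M_u[-1]$ is an extension of ordinary sheaves, so the invariants $\FF^{I_t}=\FF_t$ lift to it.

(iv) We have $\sum_t\theta_{u,t}(1)=0$, by the residue theorem for $\mathrm{tr}(\theta_u)\in H^1(U,\Ql)$.

By (i)--(iii), $u$ is determined by one scalar for each point $t$ and each class of non-trivial indecomposable summands of $\FF|_{I_t}$. Each of these contributes at least one to the right hand side of
$$
N=\mathrm{Swan}_0(\FF)+\mathrm{Swan}_\infty(\FF)+\sum_{t\in\Gm}\bigl(\mathrm{drop}_t(\FF)+\mathrm{Swan}_t(\FF)\bigr).
$$
So there are at most $N$ scalars, and (iv) is a non-trivial relation among them.
\end{proof}

For a mixed $M\in\PP(T)$, consider the graph whose vertices are the isomorphism classes of its simple constituents. Two vertices are joined if some mixed object of $\PP(T)$ is a non-split extension of one by the other. We say that $M$ is \emph{linked} if the graph of $[n]_*M$ is connected for all sufficiently divisible $n$.

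\begin{lemma}\label{ribet}
If $M$ is linked and $F$ is a torsion wall, then $M|_F$ is linked.
\end{lemma}

\begin{proof}
We have $[n]_*(M|_F)=([n]_*M)|_{F'}$, where $F'$ is defined by an $n$-th root of $\alpha$. By Lemma \ref{connected}, it suffices to prove that the graph of $M|_F$ is connected when that of $M$ is connected and the constituents of $M$ have connected Tannakian groups.

Suppose that the constituents of $M|_F$ fall into two classes with no edge between them. A mixed extension between constituents in different classes has a unique splitting, which is therefore Frobenius equivariant. By d\'evissage, every mixed object whose constituents lie in the two classes is canonically the direct sum of two parts, one for each class. So for every mixed $Z$ whose constituents are among those of $M$, we get a decomposition of $V^+(Z)$. It is given by a central idempotent of the algebra of $\Pi(T')$-endomorphisms of $V^+(Z)\otimes\KK$. By Proposition \ref{formal} this is also the algebra of $\Pi_S$-endomorphisms, where $S=c(\Gm)$.

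If $Z$ is simple, the normal subgroup $\Pi_S$ acts isotypically, because the group of $Z$ is connected. The idempotent is then $0$ or $1$, so each constituent of $M$ restricts into a single class. Now let $Z$ be an extension between two constituents that restrict into different classes. It has a unique $\Pi_S$-equivariant splitting. Since $\Pi_S$ is normal, this splitting is $\Pi(T)$-equivariant. So the graph of $M$ is disconnected, a contradiction.
\end{proof}

\begin{lemma}\label{gap}
Let $0\to\delta\to Z\to H\to0$ be a non-split extension in $\PP(T)$, with $Z$ mixed and $e(H)=1$. Then $H$ becomes punctual after at most three successive restrictions to torsion walls.
\end{lemma}

\begin{proof}
We may assume that $H$ is not punctual. Both $\delta$ and $H$ inherit a Frobenius structure from $Z$. Let $w$ be the weight of $H$ minus the weight of $\delta$, which we call the gap of the extension. We prove two claims.
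\begin{enumerate}
\item[(a)] If $H|_F$ is not punctual for any torsion wall $F$, then $w\in\{1,2\}$.
\item[(b)] Under the same hypothesis, for some torsion wall $F$ there is a mixed non-split extension of $H|_F$ by $\delta$ with gap at least $w+1$.
\end{enumerate}
The lemma follows. If the hypothesis held for $H$ and for the two successive restrictions given by (b), the last gap would be at least $3$, against (a).

For (a), take minimal representatives. The socle of $Z$ is $\delta$, and $Z/\delta$ maps onto $H$ with negligible kernel $B$. Suppose that $B$ has a simple subobject $B_0$. Then $\Ext^1(B_0,\delta)\neq0$, so $B_0=c_*\LL_{\alpha^{-1}}[1]$ for a torsion wall $F=(c,\alpha)$. Twist by $\LL_\alpha$ and apply $\pi_!$. Then $\pH^0\pi_!B$ contains $\delta$. The class of $\pi_!B$ is that of the negligible sheaf $\pi_+B$, so $\delta$ is also a constituent of $\pH^1\pi_!B$. This sheaf is a quotient of $\pi_!H$, because $Z/\delta$ has no negligible quotient and hence $\pH^1\pi_!(Z/\delta)=0$. So $H|_F\cong\delta$, against the hypothesis. Therefore $B=0$.

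Let $v$ be a primitive character that is not constant on the support of $H$, let $S=\ker v$, and let $\chi$ be a general torsion character. Since $\Pi_S$ is normal and acts non-trivially on $H$, the extension does not split over $\Pi_S$. By Proposition \ref{generic}, $Q_\chi Z$ is a non-split extension of $Q_\chi H=\FF[1]$ by $\delta$, where $\FF$ is a pure irreducible middle extension. Its class is a non-zero Frobenius equivariant map from the stalk $\FF_1$ to the stalk of $\delta$. Since $e(H)=1$, the drop of $\FF$ at $1$ is at most one, so the unipotent Jordan blocks of $I_1$ have size at most two. By \cite[1.8.4]{Del}, the weights of $\FF_1$ are one or two less than the weight of $H$. This proves (a).

For (b), write $H$ as in (F3), and take a wall $F$ with $m_F\neq0$, oriented so that $m_F<0$. It is a torsion wall. Restriction to $F$ lowers the weight of $\mathcal K_F$ by one, because $H^1_c(\Gm,\LL_\psi)$ has weight zero, and it preserves the weights of the other factors. So it raises the weight of $H$ by $|m_F|\geq1$.

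Since $H|_F\not\cong\delta$, a splitting of $0\to\delta\otimes O/y^n\to Z_n^+\to H_n^+\to0$ is unique if it exists. If it existed for all $n$, Proposition \ref{formal} would give a unique splitting of $Z$ over $\Pi_{c(\Gm)}$, and $Z$ would split. Let $n$ be the first integer for which there is none. The preimage in $Z_n^+$ of the summand $H_{n-1}^+\subseteq Z^+_{n-1}$ is a non-split extension $Z'$ of $H_n^+$ by $y^{n-1}\delta$. As $H_n^+$ is flat over $O/y^n$, the quotient $Z'/yZ'$ is an extension of $H|_F$ by $y^{n-1}\delta$, and it is also non-split. Its gap is $w+|m_F|+2(n-1)$.
\end{proof}

\begin{proposition}\label{degenerate}
Let $M$ be as in Theorem \ref{main}. There exist $n\geq1$ and a torsion flat $X$ of codimension at most $4(N-1)$ such that the constituents of $([n]_*M)|_X$ have Euler characteristic one and are all isomorphic.
\end{proposition}

\begin{proof}
The endomorphisms of $[n]_*M$ are $\bigoplus_{t^n=1}\Hom(\delta_t\ast M,M)$. So $[n]_*M$ is simple, and $M$ is linked. We now restrict to successive torsion walls, and apply $[n]_*$ whenever convenient. By Lemma \ref{ribet} the object stays linked. The maps $[n]_*$ commute with restriction, as in the proof of that lemma, so they can all be moved to the beginning.

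Suppose that some constituent $P$ has $e(P)\geq2$. By Lemma \ref{connected} we may assume that its group is connected. If $P|_F$ is reducible for some torsion wall $F$, we restrict to $F$. Otherwise, by Lemma \ref{regular}(1), $P\ast H$ is everywhere regular for some pure $H$ with $e(H)=1$. Every $\delta_t$ has finite order, so $\delta$ is the only punctual constituent of $\End\,P$. By Proposition \ref{clean}, at most $e(P)-1$ restrictions make $P\ast H$ punctual, and so break $P$ into $e(P)$ constituents. In both cases the number of constituents grows at least by the number of restrictions made. So after at most $N-1$ restrictions they all have Euler characteristic one.

Suppose that they are not all translates of each other. After applying some $[n]_*$, the graph has an edge between two constituents $H_1,H_2$ such that $H_2\ast H_1^{-1}$ is not punctual. By Lemma \ref{gap}, they become translates of each other after at most three restrictions. So after at most $3(N-1)$ further restrictions all constituents are translates of each other, and a last $[n]_*$ makes them isomorphic.
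\end{proof}

\section{Wall crossing}\label{crossing}

We call a mixed object $U\in\PP(T)$ \emph{unipotent} if all its constituents are isomorphic to $\delta$. The graded pieces of its weight filtration $W_\bullet U$ have the form $\delta\otimes U_i$, where $U_i$ is a vector space, pure of weight $i$. Put $\omega(U)=\bigoplus U_i$.

Let $\chi$ be a torsion point of $\CC(T)$. Its completed local ring is $R_T=\Ql[[s_{a_1},\ldots,s_{a_r}]]$, where $s_c$ is the logarithmic equation of the wall through $\chi$ with direction $c$. It is linear in $c$ and has weight $-2$. The completion $\hat\EE_\ba(U)$ at $\chi$ is filtered, with graded pieces $U_i\otimes R_T$. Modulo any power of the maximal ideal, $\hat\EE_\ba(W_{i-1}U)$ has weights $<i$. So every vector in $U_i$ has a unique lift of weight $i$ to $\hat\EE_\ba(W_iU)$. This defines an isomorphism
$$
\tau_\ba:\omega(U)\otimes R_T\to\hat\EE_\ba(U).
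$$
It is functorial, compatible with tensor products, and depends on $\ba$ only through the lattice $\hat\EE_\ba(U)$. In particular, $\omega$ is the restriction to unipotent objects of a fibre functor on $\PP(T)$.

Let $F$ be an oriented torsion wall, and write $T=\Gm\times T'$ as before. The $U_n^\pm$ are unipotent objects on $T'$, and the same lifting identifies $V^\pm(U)=\varprojlim\omega(U_n^\pm)$ with $\omega(U)\otimes O$. The equality $V^+[1/y]=V^-[1/y]$ preserves the weights and the filtration, and it is the identity on the graded pieces. So it is given by a matrix
$$
g_F(y)=1+x_1y^{-1}+x_2y^{-2}+\cdots\in\End(\omega(U))[y^{-1}],
$$
where $x_j$ lowers weights by $2j$. By the functoriality of $\tau$ on $T'$ and the uniqueness of the lifts,
\begin{equation}\label{transition}
\tau_{(-c,a_2,\ldots,a_r)}^{-1}\circ\tau_{(c,a_2,\ldots,a_r)}=g_F(s_c)
\end{equation}
for every torsion point $\chi\in F$ and every basis $a_2,\ldots,a_r$ of $X_*(T')$.

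Adding multiples of $c$ to the $a_i$ does not change these lattices, by Lemma \ref{sign}. So $g_F$ does not depend on the choice of $T'$. It is functorial in $U$ and compatible with tensor products, and $g_F=1$ if and only if $U$ is regular along $F$. Reversing the orientation replaces $g_F(y)$ by $g_F(-y)^{-1}$.

\begin{lemma}\label{YB}
Let $F_1,\ldots,F_m$ be the walls with $g_F\neq1$ that contain a given torsion flat of codimension two. Orient them so that their directions $c_1,\ldots,c_m$ lie in an open half-plane, and number them in angular order. Then
\begin{equation}\label{yb}
g_{F_1}(s_{c_1})\cdots g_{F_m}(s_{c_m})=g_{F_m}(s_{c_m})\cdots g_{F_1}(s_{c_1}).
\end{equation}
\end{lemma}

\begin{proof}
Take a general torsion point $\chi$ of the flat. By Lemma \ref{sign}, $\hat\EE_\ba(U)$ depends only on which of the $c_i$ are $\ba$-positive, and hence so does $\tau_\ba$. Complete $c_i$ to a basis $(c_i,b)$ of the plane lattice, with $b$ on the side of $c_{i+1},\ldots,c_m$. For the bases that begin with $(\pm c_i,b)$, the $c_j$ with $j<i$ are negative and those with $j>i$ are positive. By (\ref{transition}), the right hand side of (\ref{yb}) is therefore the transition matrix from the lattice for which all $c_i$ are positive to the one for which all are negative. If we use $-b$ instead of $b$, the signs change in the opposite order, and we get the left hand side.
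\end{proof}

\begin{lemma}\label{generate}
Let $U$ be unipotent.
\begin{enumerate}
\item Let $S$ be a subtorus. If $g_F=1$ for every torsion wall whose direction is not in $S$, then $U$ is supported on $S$.
\item The vectors of $\omega(U)$ fixed by all the $g_F$ are the invariants of $\Pi(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $S$ is the kernel of a primitive character. For general $\chi$, the constituents of the minimal representative of $Q_\chi U$ are copies of $\delta$ and Kummer sheaves. By Lemma \ref{regular}(2) there are no Kummer sheaves, so it is a sum of copies of $\delta$. By Proposition \ref{generic}, $e_S(U)=e(U)$.

(2) Let $U\neq 0$, and let $U_0\neq0$ be its largest subobject that is a sum of copies of $\delta$. The space of fixed vectors is Frobenius stable and contains $\omega(U_0)$. By induction on the length, its image in $\omega(U/U_0)$ consists of invariants. So it is $\omega(U')$ for a mixed subobject $U'\supseteq U_0$. By (1), $U'$ is supported at $1$, so $U'=U_0$.
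\end{proof}

The next proposition is pure linear algebra. It rests on two known results. The first is a theorem of Blumenthal and First \cite[Theorem 1.1]{BF}, which corrects a result of Laffey: every generating set of the algebra of $n\times n$ matrices over a field contains a generating subset with at most $2n-1$ elements. The second was deduced by Bonnice and Edelstein \cite{BE} from Hansen's generalization \cite{Han} of the Sylvester--Gallai theorem (see also \cite[Corollary 1.1]{GK}): a finite set of points of rank at least $2m-1$ in a real projective space contains $m$ independent points whose span contains no other point of the set.

\begin{proposition}\label{SG}
Let $V_0$ be a vector space of dimension $n$ over an algebraically closed field. Suppose given, for each oriented torsion wall $F$, a rational function $g_F$ of one variable with values in $\mathrm{GL}(V_0)$ and $g_F(\infty)=1$. Assume that $g_F=1$ for all but finitely many $F$, that reversing the orientation replaces $g_F(y)$ by $g_F(-y)^{-1}$, and that (\ref{yb}) holds for every torsion flat of codimension two. If the values of the $g_F$ act irreducibly on $V_0$, then the directions of the walls with non-scalar $g_F$ span a space of dimension at most $2n-1+2\lfloor\log_2n\rfloor$.
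\end{proposition}

\begin{proof}
Scalar factors cancel in (\ref{yb}), so we discard the walls with scalar $g_F$. By Burnside's theorem and \cite{BF}, there are at most $2n-1$ walls whose values already act irreducibly. Let $\Lambda\subseteq X_*(T)\otimes\mathbb Q$ be the span of their directions, and $G_0$ the group generated by their values. It is connected, being generated by irreducible curves through the identity.

The walls with direction outside $\Lambda$ define finitely many points $P$ in the projective space of $(X_*(T)\otimes\mathbb Q)/\Lambda$. Let $\mathcal A_P\subseteq\End(V_0)$ be the unital algebra generated by the values of the walls over $P$.

We claim that $G_0$ normalizes $\mathcal A_P$. Take a wall with direction in $\Lambda$, a wall over $P$, and a flat of codimension two in their intersection. We can choose the half-plane in Lemma \ref{YB} so that the first of these two walls is $F_1$. Then $F_2,\ldots,F_m$ all lie over $P$. Let $\mathcal B\subseteq\mathcal A_P$ be the algebra generated by their values. Let $\mathcal B_u\subseteq\mathcal B$ be the one generated by the values of the product $g_{F_2}(s_{c_2})\cdots g_{F_m}(s_{c_m})$ on the line $s_{c_1}=u$.

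If we fix $s_{c_i}$ for some $i\geq2$, this product is a rational function of $u$. Its value at $u=\infty$ is $g_{F_i}(s_{c_i})$, because all the other $s_{c_j}$ become infinite. Generating $\mathcal B$ is an open condition, so $\mathcal B_u=\mathcal B$ for all but finitely many $u$. By (\ref{yb}), conjugation by $g_{F_1}(u)$ maps $\mathcal B_u$ into $\mathcal B$. So almost all values of $g_{F_1}$ normalize $\mathcal B$, and then all of them do. For a fixed $F_1$ the algebras $\mathcal B$ generate $\mathcal A_P$, and the claim follows.

The radical of $\mathcal A_P$ maps $V_0$ to a proper $G_0$-stable subspace, so it is zero. The connected group $G_0$ fixes the central idempotents of $\mathcal A_P$, so they are trivial. Hence $\mathcal A_P$ is a matrix algebra of size at least two.

Suppose that the line through two of our points $P,P'$ contains no third one. Take a wall over $P$ and a wall over $P'$. They are the only walls containing a flat of codimension two in their intersection, so their values commute by (\ref{yb}). Thus $\mathcal A_P$ and $\mathcal A_{P'}$ commute.

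If the set of points $P$ has rank at least $2m-1$, the theorem of Bonnice and Edelstein therefore gives $m$ pairwise commuting matrix algebras of size at least two in $\End(V_0)$. This forces $2^m\leq n$. So the rank is at most $2\lfloor\log_2n\rfloor$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proposition}\label{deform}
Let $T=S\times T'$ with $S=\Gm^d$, and let $X$ be the flat over the trivial character of $S$. Let $M$ be simple and pure, with connected Tannakian group and $e(M)=N$. If $M|_X$ is unipotent, then for some isogeny $\varphi$ the object $\varphi_*\End\,M$ is supported on a subtorus of dimension at most $d+2N-1+2\lfloor\log_2N\rfloor$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a finite set of torsion walls outside which $\Mel_!(M)=\Mel_*(M)$. Direct image by $[n]\times\mathrm{id}$ preserves the hypotheses. It replaces a wall with direction $(\lambda,c)\in X_*(S)\oplus X_*(T')$ by finitely many walls with direction proportional to $(n\lambda,c)$. So we may assume that, for every wall in $\Sigma$, the component $c$ is either zero or primitive.

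We identify $X$ with $\CC(T')$. The objects $M_I$ are unipotent on $T'$. For every oriented torsion wall $F$ of $\CC(T')$, their matrices $g_F$ define in the limit a series $g_F(z)\in\End_R(V(M))[[z^{-1}]]$ with constant term $1$. The same holds for every mixed object whose restriction to $X$ is unipotent.

\emph{Step 1: $g_F$ is rational.} Let $c$ be the direction of $F$. Let $\Sigma_F$ be the set of walls in $\Sigma$ that contain $F$ and have a direction of the form $(\lambda,c)$. Put $D=\prod_{\Sigma_F}(z+\lambda(y))\in R[z]$, where $\lambda(y)=\sum\lambda_iy_i$.

Complete at a general torsion point of $F$ the two bundles $\EE_\ba(M)$ with $\ba=(a_1,\ldots,a_d,\pm c,\ldots)$. The isomorphisms $\tau$ for the $M_I$ trivialize both of them. By Lemma \ref{sign}, they can differ only along the walls in $\Sigma_F$. So a power of $D$ clears the denominators of the transition matrix and of its inverse.

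The boundary terms in the direction $c$ vanish at the generic points of $X$, so the identification of the two bundles commutes with reduction modulo $I$. By (\ref{transition}), the transition matrix is $g_F(s_c)$ modulo every $I$. Hence $D^jg_F^{\pm1}$ contains no negative powers of $z$ for large $j$, that is,
$$
g_F\in\mathrm{GL}\bigl(V(M)\otimes R[z,D^{-1}]\bigr).
$$
In particular $g_F=1$ if $\Sigma_F$ is empty, which is the case for all but finitely many $F$. The relations (\ref{yb}) hold for these rational functions, since they hold modulo every $I$.

\emph{Step 2: scalars.} The units of $R[z,D^{-1}]$ with value $1$ at infinity are the products $\prod(z+\lambda(y))^{m_\lambda}$ with $\sum m_\lambda=0$. Suppose given one such unit $h_F$ for each $F$. Let $H$ be the convolution of the $\mathcal K_{\tilde F}^{m_\lambda}$, for all $F$ and all $\tilde F\in\Sigma_F$, where $\tilde F$ is oriented by $(\lambda,c)$. Since $\mathcal K_{\tilde F}|_X=\mathcal K_F$, we have $H|_X\cong\delta$. By Step 1, the function $g_F$ of $H$ is a unit of the same kind, and its order along $\tilde F$ is $m_\lambda$. So it is equal to $h_F$.

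\emph{Step 3: the group.} Let $G_1\subseteq\mathrm{GL}(V(M)\otimes\KK)$ be the algebraic group generated by the values of the $g_F$, and let $G_2$ be the image of $\Pi_S$. The latter is a normal subgroup of a connected reductive group that acts irreducibly. So it is reductive and acts isotypically. We claim that $G_1=G_2$.

Let $P$ be a mixed object such that $P|_X$ is unipotent. By Lemma \ref{generate}(2) and Proposition \ref{formal}, the vectors of $V(P)\otimes\KK$ fixed by all the $g_F$ are the invariants of $\Pi_S$. Applying this to the tensor constructions on $M$ gives $G_1\subseteq G_2$, since a reductive group is determined by its invariants.

Conversely, by Chevalley's theorem $G_1$ is the stabilizer of a line $L\subseteq V(P)\otimes\KK$, for some tensor construction $P$ on $M$. Each $g_F$ acts on $L$ by a scalar $h_F$. Both $h_F$ and $h_F^{-1}$ are integral over the normal ring $R[z,D^{-1}]$, so $h_F$ is a unit as in Step 2. Let $H$ be the corresponding object. The line $L\otimes V(H^{-1})$ is fixed by all the $g_F$, hence by $\Pi_S$. So $\Pi_S$ stabilizes $L$, and $G_2\subseteq G_1$.

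\emph{Step 4: conclusion.} Over an algebraic closure of $\KK$, the space $V(M)$ is a sum of copies of one irreducible representation $V_0$ of $G_1$. By Proposition \ref{SG}, there is a subtorus $S'\subseteq T'$ of dimension at most $2N-1+2\lfloor\log_2N\rfloor$ such that $g_F$ is scalar whenever the direction of $F$ is not in $S'$. These $g_F$ act trivially on $V(\End\,M)$. By Lemma \ref{generate}(1), every $(\End\,M)_I$ is supported on $S'$.

Now continue the restriction along a basis of $X_*(S')$. The group $\Pi(T'/S')$ acts trivially on the resulting module. By Proposition \ref{formal} for the subtorus $S\times S'$, the object $\End\,M$ is supported on $S\times S'$.
\end{proof}

It remains to remove the isogenies and to pass from $\End\,M$ to $M$.

\begin{lemma}\label{descent}
Let $M\in\PP(T)$ be simple and pure, and suppose that $\End\,M$ is supported on finitely many translates of a subtorus $S$. Then $M\cong\HH_{A,\rho}\ast M_0$ with $M_0$ pure and supported on a translate of $S$.
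\end{lemma}

\begin{proof}
Take a basis $\ba$ that begins with a basis of $X_*(S)$. After the first $\dim S$ steps in the construction of $\EE_\ba(\End\,M)$ we are left with a punctual complex. So this lattice does not change if we change the signs of the remaining basis vectors. Hence $\End\,M$ is regular along every wall whose direction is not in $S$. By Lemma \ref{regular}(1), the same holds for $M_0=M\ast H^{-1}$, for some pure $H$ with $e(H)=1$. Up to a translation, $H$ is some $\HH_{A,\rho}$. By (F3), $\det M_0$ is supported on a translate of $S$.

Let $v$ be a primitive character trivial on $S$, and $\chi$ a general torsion character. Both the determinant and the object $\End$ of $v_!(M_0\otimes\LL_\chi)$ are punctual. Every point of $\Gm(k)$ has finite order, so $v_!(M_0\otimes\LL_\chi)$ has finite Tannakian group, and it is punctual by (F4). By Proposition \ref{generic}(2), $v$ is constant on the support of $M_0$. Since this holds for every such $v$, the support lies in a translate of $S$.
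\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n$ and $X$ as in Proposition \ref{degenerate}, and let $d\leq4(N-1)$ be the codimension of $X$. Twisting $[n]_*M$ by a torsion Kummer sheaf, we may assume that $X$ lies over the trivial character. The common constituent of the restriction is an object of Euler characteristic one on $T'\subseteq T$. Convolving with its inverse makes the restriction unipotent. By Lemma \ref{connected}, another power map makes the Tannakian group connected, and the object remains simple.

So Proposition \ref{deform} applies. The effect of all these operations on $\End\,M$ is a Kummer twist and the direct image by an isogeny. Therefore $\End\,M$ is supported on finitely many translates of a subtorus of dimension at most $4(N-1)+2N-1+2\lfloor\log_2N\rfloor$. We conclude by Lemma \ref{descent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sums}]
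The sum $\widehat M(\chi^n)$ is the one attached to $[n]_*M$ and $\chi$. By Lemma \ref{connected} we can choose $n$ so that the non-negligible constituents of $[n]_*M$ have connected Tannakian groups. Such a constituent $P$ is not isomorphic to a non-trivial translate, since $\End\,P$ would then contain a $\delta_t$ with $t\neq1$. Apply to each of them Theorem \ref{main}, or (F3) if $e(P)=1$. The sums are additive in exact sequences and multiplicative for $\ast_!$, and by (F1) they vanish on negligible sheaves for general $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{group}]
Let $P_1,\ldots,P_m$ be the objects that correspond to the simple ideals of the Lie algebra of $G$. Their Tannakian groups are connected and adjoint. By Theorem \ref{main}, $\End\,P_i$ is supported on a subtorus $S_i$ of dimension at most $9e(P_i)$. So is $P_i$, which lies in the category generated by $\End\,P_i$. The centre of $G$ acts trivially on $\End\,M$, so $\End\,M$ lies in the category generated by the $P_i$. It is therefore supported on $S_1\cdots S_m$, and Lemma \ref{descent} applies.
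\end{proof}

\section{Examples}\label{examples}

\subsection{Lines}
Let $N\geq2$, and let $b_1,\ldots,b_{N+1}\in k$ be distinct. Embed $Y=\mathbb A^1\setminus\{b_1,\ldots,b_{N+1}\}$ in $T=\Gm^{N+1}$ by $z\mapsto(z-b_1,\ldots,z-b_{N+1})$, and let $M$ be the constant sheaf on $Y$ shifted by one. Then $e(M)=N$, no non-trivial translation preserves $Y$, and
$$
\widehat M(\chi)=-\sum_z\chi_1(z-b_1)\cdots\chi_{N+1}(z-b_{N+1}).
$$
Along the wall $\chi_i=\mathbf 1$ the only boundary term comes from the point $b_i$, so $\EE_F^+(M)$ has colength one in $\EE_F^-(M)$. Since $N\geq2$, the two lattices are not proportional. On the other hand, if $M\cong\HH_{A,\rho}\ast M_0$ with $M_0$ supported on a translate of $S$, they are proportional along every wall whose direction is not in $S$. So $S=T$, and the bound in Theorem \ref{main} cannot be less than $N+1$.

\subsection{Sheaves invariant under a translation}
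Let $p$ be odd and $H=\LL_{\psi(x_1+\cdots+x_r)}[r]$ on $\Gm^r$. Let $\varphi:T\to\Gm^r$ be the isogeny of degree two obtained by adjoining a square root of $x_1\cdots x_r$, and $\LL$ the corresponding quadratic Kummer sheaf. Then $M=\varphi^*H$ is pure and irreducible, with $e(M)=2$, and
$$
\End\,M=\varphi^*\bigl(\delta\oplus H\ast(H\otimes\LL)^\vee\bigr).
$$
The object $H\ast(H\otimes\LL)^\vee$ is an external product of non-punctual objects on $\Gm$, so the support of $\End\,M$ is all of $T$. Hence any decomposition $M\cong\HH_{A,\rho}\ast M_0$ has $\dim S=r$, which is arbitrarily large. This shows that the hypothesis on translates in Theorem \ref{main} is needed.

\end{document}
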